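\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\He}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\kos}{/\!\!/}
\newcommand{\lot}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
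\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cone}{cone}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title[Stratification for Hecke algebras]{\bf Stratification by support varieties for Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\He_q(d)$ be the Iwahori--Hecke algebra of the symmetric group. Over $\C$, Nakano and Xiang showed that the complexity of a module is the dimension of its support variety. We prove, over every field, that support varieties classify the thick subcategories of the stable module category which are closed under parabolic restriction followed by induction. The localizing subcategories with this property are classified as well. We also obtain a Quillen stratification of the space of supports and an intersection formula that contains the complexity formula as a special case. The main ingredient is a formality theorem for Frobenius twists over the $q$-Schur algebra. An example shows that the classification fails for general Weyl groups.
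\end{abstract}
\maketitle

\section{Introduction}

\subsection{} The support variety of a module for a finite group records much more than its complexity. Benson, Carlson and Rickard \cite{BCR} proved that supports classify the thick tensor ideals of the stable module category, and Benson, Iyengar and Krause \cite{BIK3} did the same for localizing ideals. The space of supports itself is described by Quillen's stratification \cite{Qu}. These results depend on the tensor product and on elementary abelian subgroups, and a Hecke algebra has neither.

For $\He_q(d)$ over $\C$, Nakano and Xiang \cite{NX} used the cohomology ring computed in \cite{BEM} to attach a variety $V(M)$ to each module $M$. Their main result is that the complexity satisfies $c(M)=\dim V(M)\le c(\C)$. In characteristic zero there are also Hochschild support varieties, by Linckelmann's finite generation theorem \cite{Li}. Erdmann \cite{Er} discusses the difficulties in positive characteristic.

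In this paper we define $V(M)$ over an arbitrary field and determine exactly what it remembers about $M$. The main theorem (Theorem~\ref{thm:main}) states that in the bounded derived category
\[
V(N)\subseteq V(M)\iff N\in\Thick\Bigl(\bigoplus_{\lambda\vDash d}\He_q(d)\otimes_{\He_q(\lambda)}M\Bigr),
\]
and that every closed set is a support. Hence supports classify the thick subcategories closed under the functors $\He_q(d)\otimes_{\He_q(\lambda)}-$. There is a parallel statement for infinite-dimensional modules. One consequence is the formula
\[
\dim\bigl(V(M)\cap V(N)\bigr)=\max_{\lambda\vDash d}\ r\bigl(\Ext^\bullet_{\He_q(\lambda)}(M,N)\bigr),
\]
where $r$ denotes rate of growth. Over $\C$ our varieties agree with those of \cite{NX}, and to our knowledge the classification is new in that case too. For $q=1$ it recovers the theorems of \cite{BCR,BIK3} for symmetric groups.

\subsection{} Section 2 fixes notation and recalls the support theory of \cite{BIK1,BIK2}. In Section 3 we construct Hochschild classes that behave like the Chern classes of the reflection representation. As in the work of Venkov \cite{Ve} on groups, they give finite generation. We need them chiefly to reduce the classification to the \emph{cuspidal} part of each parabolic subalgebra, where the top class is invertible.

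Section 4 shows that the derived endomorphism algebra of a Frobenius twist of the natural module for quantum $GL_n$ is a truncated polynomial algebra with zero differential. In Section 5 this is used to identify the cuspidal part with a category of modules over a graded complete intersection. The main theorem, its consequences for complexity and the comparison with \cite{NX} are in Section 6. Section 7 concerns other Weyl groups.

\section{Notation and Preliminaries}

\subsection{}\label{s:notation} Let $k$ be a field of characteristic $p\ge0$, let $q\in k^\times$, and let $l$ be the least positive integer with $1+q+\dots+q^{l-1}=0$. We assume that $l$ exists, since otherwise $\He_q(d)$ is semisimple. Thus $q$ is a primitive $l$th root of unity with $l\ge2$, or $q=1$ and $l=p$. A composition is \emph{$l$-$p$-parabolic} if each part is $1$ or of the form $lp^r$ with $r\ge0$. When $p=0$ only $r=0$ is allowed, and $p^0=1$.

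Let $W$ be a Young subgroup of $\Sigma_d$ with set of simple reflections $\Pi$. Its Hecke algebra $\He$ has basis $\{T_w\}$, with $(T_s-q)(T_s+1)=0$ for $s\in\Pi$. It is split and symmetric, with dual basis $T_w^\vee=q^{-\ell(w)}T_{w^{-1}}$, and it has an automorphism given by $T_s^\#=-qT_s^{-1}$. For $J\subseteq\Pi$ let $\He_J$ be the parabolic subalgebra. If $\lambda$ is the composition corresponding to $J$, then $\He_J=\He_q(\lambda)=\bigotimes_i\He_q(\lambda_i)$. The algebra $\He$ is free over $\He_J$ on either side and has $\He_J$ as a bimodule summand. We write $k$ for the trivial module, $\downarrow$ for restriction and $\uparrow$ for induction.

Suppose that $w$ has minimal length in $wW_J$ and $wJw^{-1}=J'\subseteq\Pi$. Then conjugation by $T_w$ is an isomorphism $\He_J\to\He_{J'}$ that reorders the tensor factors. We call it a \emph{conjugation}. One has ${}^wM{\uparrow^\Pi}\cong M{\uparrow^\Pi}$. For $J,J'\subseteq K$ the Mackey formula \cite{DJ} is the natural isomorphism
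\begin{equation}\label{eq:mackey}
M{\uparrow_J^K}{\downarrow_{J'}}\cong\bigoplus_w {}^w\bigl(M{\downarrow_{J\cap w^{-1}J'w}}\bigr){\uparrow^{J'}},
\end{equation}
where $w$ runs over the distinguished representatives of $W_{J'}\backslash W_K/W_J$.

\begin{defn}
Put $\Theta_JM=\He\otimes_{\He_J}M$ and $\Theta=\bigoplus_{J\subseteq\Pi}\Theta_J$. A thick or localizing subcategory is a \emph{parabolic ideal} if it is closed under $\Theta$.
\end{defn}

The permutation modules $\Theta_Jk$ generate $\D^b(\He)$ as a thick subcategory; see Section~\ref{s:schur}. For $q=1$ we have $\Theta_JM\cong\Theta_Jk\otimes M$, so parabolic ideals are then the same as tensor ideals.

\subsection{} All triangulated categories and functors below carry their dg enhancements. For a finite-dimensional algebra $A$, let $\T(A)$ be the ind-completion of $\D^b(A)$. It is compactly generated, its compact objects form $\D^b(A)$, and it is equivalent to the homotopy category of complexes of injective modules. If $A$ is self-injective, then $\T(A)/\Loc(A)$ is the stable category $\operatorname{StMod}A$ of all modules \cite{Kr}. Put $\T_J=\T(\He_J)$.

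Let a graded commutative noetherian ring $R$ of finite Krull dimension act centrally on a compactly generated category $\T$. We write $\Spec R$ for the set of \emph{homogeneous} primes and $Z(a)$ for the zero set of an element or ideal $a$. The cone of $a\in R$ on $X$ is denoted $X\kos a$. In \cite{BIK1,BIK2} there are functors $\Gamma_\p$ onto the subcategories $\Gamma_\p\T$ of $\p$-local, $\p$-torsion objects, and $\supp X=\{\p:\Gamma_\p X\ne0\}$. We use the following properties.
\begin{itemize}
\item[(S1)] $\Loc(X)=\Loc(\Gamma_\p X:\p\in\Spec R)$.
\item[(S2)] $\supp(X\kos a)=\supp X\cap Z(a)$. If $\supp X\subseteq Z(a)$, then $X\in\Loc(X\kos a)$.
\item[(S3)] If $G$ is a compact generator and $\Hom^\bullet(G,X)$ is finitely generated, then $\supp X=\Supp_R\Hom^\bullet(G,X)$.
\item[(S4)] An $R$-linear exact functor that preserves coproducts commutes with $\Gamma_\p$.
\item[(S5)] If the action extends along $R\to R'$ and $\q\in\Spec R'$ lies over $\p$, then $\Gamma_\q\T\subseteq\Gamma_\p\T$. If $R'$ is finite over $R$, then $\Gamma_\p\T$ is the product of these $\Gamma_\q\T$.
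\item[(S6)] If $X,Y$ are compact and $Y\in\Loc(X)$, then $Y\in\Thick(X)$ \cite{Ne}.
\end{itemize}
A nonzero localizing subcategory is \emph{minimal} if each of its nonzero objects generates it.

\subsection{} We shall also apply $\Gamma_\p$ to functors.

\begin{lemma}\label{lem:functors}
\begin{itemize}
\item[(a)] Let $J\subseteq K$. Restriction is compact in the category of coproduct-preserving dg functors $\T_K\to\T_J$, and its graded endomorphism ring is $\HH^\bullet(\He_J,\He_K)$.
\item[(b)] Let $F$ be a compact object of an $R$-linear category, with $\End^\bullet(F)$ finite over $R$. Then $\End^\bullet(\Gamma_\p F)$ is the graded $\p$-adic completion of $\End^\bullet(F)_\p$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $A=\He_K$ and $B=\He_J$. By derived Morita theory \cite{Toe}, the functor category is the ind-completion of $\D^b(B)\otimes\D^b(A)^{\rm op}$. The algebras are split, so by the K\"unneth formula $(N,M)\mapsto N\otimes M^*$ identifies it with $\T(B\otimes A^{\rm op})$. Let $X$ be a finite-dimensional bimodule that is projective over $A$. Since $A$ is symmetric, there is a natural isomorphism
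\[
\RHom_B(N,X\otimes_AM)\cong\RHom_{B\otimes A^{\rm op}}(N\otimes M^*,X).
\]
Thus $X\otimes_A-$ corresponds to the compact object $X$. Take $X=A$.

(b) We have $\End^\bullet(\Gamma_\p F)=\Hom^\bullet(\Gamma_{Z(\p)}F,F_\p)$ and $\Hom^\bullet(F,F_\p)=\End^\bullet(F)_\p$. The object $\Gamma_{Z(a)}X$ is the homotopy colimit of the $(X\kos a^i)[-1]$. So if $N=\Hom^\bullet(X,Y)$ has bounded $a$-power torsion, the Milnor sequence gives $\Hom^\bullet(\Gamma_{Z(a)}X,Y)=\varprojlim N/a^iN$. Apply this successively to generators of $\p$. At each stage $N$ is finite over a graded noetherian ring, so its torsion is bounded.
\end{proof}

\section{Cohomology and Support Varieties}

\subsection{\bf Sheaves on the orbit space}
Let $m=|\Pi|$, let $\mathfrak h$ be the real reflection representation of $W$, of dimension $m$, and put $Y=(\mathfrak h\otimes\C)/W$. Stratify $Y$ by stabilizers. Each connected stratum meets a face of the closed real chamber, of type $J$ say, and has complex codimension $|J|$. Near that face, $Y$ is the product of a ball with a neighbourhood of $0$ in the corresponding space for $W_J$.

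The fundamental group of the open stratum is the braid group of $W$. It acts on any $\He$-bimodule $X$, the generators acting by $x\mapsto T_sxT_s^{-1}$. Let $\F(X)$ be the underived direct image to $Y$ of this local system. It is constructible, and its stalk on the face $J$ is the centralizer $X^{\He_J}$. Since $Y$ is a cone, $\Ho^\bullet(Y,\F(X))$ is $X^\He$ in degree $0$, and cohomology with support in $\{0\}$ equals cohomology with compact support.

The complex orientation identifies $\Ho_c^{2m}(Y,\F(X))$ with the coinvariants $X/[\He,X]$. Composing with $\Tr(x)=\sum_wT_wxT_w^\vee$ gives a natural map
\begin{equation}\label{eq:top}
\Ho^{2m}_{\{0\}}(Y,\F(X))\longrightarrow X^\He.
\end{equation}

\begin{lemma}\label{lem:purity}
If $X$ is an injective bimodule, then \eqref{eq:top} is bijective and $\Ho^i_{\{0\}}(Y,\F(X))=0$ for $i\ne2m$.
\end{lemma}

\begin{proof}
The first assertion holds because $\Tr\colon X/[\He,X]\to X^\He$ is bijective for a free bimodule over a symmetric algebra.

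For the second we use the two-sided Coxeter complex of $\He_J$, whose terms are sums of the bimodules $\He_J\otimes_{\He_K}\He_J$. By \cite{Ka,LS} its only homology is a copy of $\He_J$ twisted on one side by $\#$, generated by $\sum_{w\in W_J}(-1)^{\ell(w)}T_w\otimes T_w^{-1}$. Since $X$ is injective as an $\He_J$-bimodule, we obtain an exact sequence
\begin{equation}\label{eq:coxeter}
0\to X^{\He_J}\to\bigoplus_{s\in J}X^{\He_{J\setminus s}}\to\cdots\to X\xrightarrow{\ \nu_J\ }(X^\#)^{\He_J}\to0.
\end{equation}
Here $\nu_J(x)=\sum_{w\in W_J}(-1)^{\ell(w)}T_wxT_w^{-1}$, and $X^\#$ is $X$ with its right action twisted.

Following Fox and Neuwirth \cite{FN}, consider the real part map $\pi\colon Y\to\mathfrak h/W$ onto the closed chamber. Its fibre over the face $J$ is $\mathfrak h/W_J$. This fibre has one cell of dimension $m-|K|$ for each $K\subseteq J$, on which $\F(X)$ has stalk $X^{\He_K}$. Its compactly supported cochain complex is \eqref{eq:coxeter} without the last term. Hence $R^i\pi_!\F(X)=0$ for $i\ne m$, and $\mathcal G=R^m\pi_!\F(X)$ is constant on each face $J$, with stalk $X/\ker\nu_J$.

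We claim that the generization map from the face $J$ to the open face is induced by $\nu_J$. Let $O\subseteq\mathfrak h$ be a small $W_J$-stable ball centred on the face, and let $O'$ be the open chamber of $W_J$. The germ defined by $x\in X$ is represented by the constant section $x$ on the contractible set $O+iO'$. This set meets a nearby generic fibre in all $|W_J|$ chambers of $W_J$. To compare these contributions, one moves the real part across the walls while the imaginary part stays in $O'$. The resulting braids are the positive lifts of the elements $w\in W_J$, where we take this direction of crossing to be positive. The orientation changes by $(-1)^{\ell(w)}$, which proves the claim.

Thus $\mathcal G$ is the subsheaf of the constant sheaf $X$ with stalks $(X^\#)^{\He_J}$. By \eqref{eq:coxeter} for $X^\#$ and $J=\Pi$, its compactly supported cohomology lies in degree $m$. The Leray spectral sequence finishes the proof.
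\end{proof}

\subsection{\bf Chern classes}

\begin{theorem}\label{thm:chern}
There are classes $c_j(\He)\in\HH^{2j}(\He)$, with $c_0=1$ and $c_j=0$ for $j>m$, such that:
\begin{itemize}
\item[(a)] $c_j(\He)$ and $c_j(\He_J)$ have the same image in $\HH^{2j}(\He_J,\He)$;
\item[(b)] the cone of $c_m(\He)\colon\He\to\He[2m]$ lies in the thick subcategory generated by the bimodules $\He\otimes_{\He_J}\He$ with $J\ne\Pi$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose an injective bimodule resolution $\He\to I^\bullet$ and put $\F^\bullet=\F(I^\bullet)$. Then $\mathbb H^\bullet(Y,\F^\bullet)=\HH^\bullet(\He)$. Passing to a small neighbourhood of a point on the face $J$ is restriction to $\HH^\bullet(\He_J,\He)$.

Apply Lemma~\ref{lem:purity} to $\He_J$. The local cohomology sheaves of $\F^\bullet$ along a stratum of type $J$ vanish in degrees below $2|J|$. In degree $2|J|$ one gets a local system with fibre $\He^{\He_J}$. A loop in the stratum is a braid of multiple points, and its monodromy is conjugation by the corresponding cabled braid. Such a braid permutes the $T_s$ with $s\in J$, so the conjugation commutes with the map $\Tr$ for $\He_J$. Therefore $1\in\He^{\He_J}$ is a global section of the local system.

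Let $Y_j$ be the union of the strata of codimension at most $j$. The sections $1$ on the strata of codimension $j$ define a class with support in those strata, and so a class in $\mathbb H^{2j}(Y_j,\F^\bullet)$. Cohomology with support in $Y\setminus Y_j$ vanishes below degree $2j+2$. The class therefore extends uniquely to $Y$, and the extension is $c_j(\He)$.

The same construction applies to any bimodule with a chosen central element. It is natural in this pair, and by uniqueness it commutes with passing to a neighbourhood of the face $J$. Both classes in (a) are thus the class attached to the element $1$ of the $\He_J$-bimodule $\He$.

For (b), let $m>0$ and triangulate the link of $0$ compatibly with the strata. Then $\Ho^\bullet_{\{0\}}(Y,\F(X))$ is computed by a complex $X^\He\to\mathcal C^0\to\dots\to\mathcal C^{2m-1}$, natural in $X$. Each $\mathcal C^i$ is a finite sum of spaces $X^{\He_J}$ with $J\ne\Pi$. Append the map \eqref{eq:top}. By Yoneda's lemma the result is $\Hom(-,X)$ applied to a complex
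\[
0\to\He\to\mathcal C_{2m-1}\to\dots\to\mathcal C_0\to\He\to0,
\]
in which each $\mathcal C_i$ is a sum of bimodules $\He\otimes_{\He_J}\He$ with $J\ne\Pi$. This complex is exact by Lemma~\ref{lem:purity}. By construction $\pm c_m$ is the image of $1$ under its iterated connecting map, so it represents $\pm c_m$.
\end{proof}

We write $e_J=c_{|J|}(\He_J)$ and call it the \emph{Euler class}. By (a), it restricts to zero on every proper parabolic subalgebra of $\He_J$.

\subsection{\bf Support theory}
Regard $\HH^\bullet(\He_J)$ as a subring of $\HH^\bullet(\He_J,\He)$. Let $R$ be the ring of classes in $\HH^{\rm ev}(\He)$ whose restriction to $\HH^\bullet(\He_J,\He)$ lies in $\HH^\bullet(\He_J)$ for every $J$. Then $R$ acts on each $\T_J$, and restriction and induction are $R$-linear. Taking $J=\emptyset$ shows that $R^0=k$. By Theorem~\ref{thm:chern}(a), the polynomial ring $C=k[c_1,\dots,c_m]$ maps to $R$.

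\begin{prop}\label{prop:fg}
For every finite-dimensional $\He_J$-bimodule $X$, the $C$-module $\HH^\bullet(\He_J,X)$ is finitely generated. In particular, so are $R$ and $\Ext^\bullet_{\He_J}(M,N)$ for $M,N\in\D^b(\He_J)$.
\end{prop}

\begin{proof}
Use induction on $|J|$. By Theorem~\ref{thm:chern}(b) and Frobenius reciprocity, $\Ext^\bullet(\cone(e_J),X)$ is finitely generated. Up to a shift it contains $\HH^\bullet(\He_J,X)/e_J\HH^\bullet(\He_J,X)$. Now apply the graded Nakayama lemma.
\end{proof}

The next definition is that of \cite{NX}, with $R$ as the ring of operators.

\begin{defn}
The \emph{support variety} of $M\in\D^b(\He)$ is
\[
V(M)=\bigcup_{J\subseteq\Pi}\Supp_R\Ext^\bullet_{\He_J}(k,M)\subseteq\Spec R.
\]
\end{defn}

Since $\Theta k$ is a compact generator, (S3) gives $V(M)=\supp M$. Lemma~\ref{lem:functors}, applied to identity functors, shows that
\begin{equation}\label{eq:nonzero}
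\Gamma_\PP\T_\Pi\ne0\ \ (\PP\in\Spec R),\qquad\Gamma_\q\T_J\ne0\ \ (\q\in\Spec\HH^{\rm ev}(\He_J)).
\end{equation}

\section{Frobenius Twists and Formality}

\subsection{\bf The $q$-Schur algebra}\label{s:schur}
Fix $n\ge d$. Let $A=\bigoplus_aA(a)$ be the Dipper--Donkin bialgebra of quantum $n\times n$ matrices, with generators $t_{ij}$. Let $S=A(d)^*$ be the $q$-Schur algebra and $\V$ the natural module. Modules and bimodules over $S$ are comodules and bicomodules of degree $d$ over $A$. They can be tensored, and the linear dual of a tensor product is the tensor product of the duals. We need the following facts from \cite{DD} and \cite[Chapters 2--4]{Do}, which are classical when $q=1$.
\begin{itemize}
\item[(Q1)] $S$ is split and has finite global dimension. On either side, $A(d)$ is the direct sum, over the weights $\alpha$, of the products $\Sym^\alpha=\bigotimes_i\Sym^{\alpha_i}$ of symmetric powers of the natural module on that side. These are injective, and $\dim\Hom_S(X,\Sym^\alpha\V)$ is the multiplicity of the weight $\alpha$ in $X$. The symmetric algebras are skew polynomial rings.
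\item[(Q2)] $S=\End_{\He_q(d)}(\V^{\otimes d})$, and $\V^{\otimes d}$ is the sum of the permutation modules $M^\alpha$. The idempotent $f$ of weight $(1^d)$ satisfies $fSf\cong\He_q(d)$ and $f\Sym^\alpha\V\cong M^\alpha$.
\item[(Q3)] The $t_{ij}^l$ generate a central sub-bialgebra isomorphic to the bialgebra for $q=1$. Over it, $A$ is free on the ordered monomials with all exponents less than $l$. We write $X\mapsto X^{[1]}$ for the resulting Frobenius twist.
\item[(Q4)] Every simple module killed by $f$ has the form $X'\otimes X^{[1]}$ with $X$ of positive degree (Steinberg's tensor product theorem).
\end{itemize}
By (Q1) and (Q2), permutation modules generate $\D^b(\He_q(d))$. Taking tensor products gives the same for $\D^b(\He_J)$.

For the rest of this section let $d=lu$ with $u=p^r$. A bar denotes the corresponding object for $q=1$ in degree $u$. So $\bar S$ is the classical Schur algebra $S(n,u)$, a quotient of $S$. Let $\bar L$ be the $r$th Frobenius twist of the classical natural module, and let $L=\bar L^{[1]}$. This is the simple module of highest weight $(d)$. Its weights are the permutations of $(d,0,\dots,0)$.

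Part (a) below is the quantum form of Pirashvili's vanishing lemma (cf.\ \cite{FS}).

\begin{lemma}\label{lem:vanish}
\begin{itemize}
\item[(a)] If $X$ and $X'$ have positive degrees adding up to $d$, then $\RHom_S(L,X\otimes X')=0$.
\item[(b)] $A(d)\lot_SL\cong L[2d-2]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Tensor together injective resolutions of $X$ and $X'$. The terms of the result are summands of sums of modules $\Sym^\alpha\V$ in which $\alpha$ has at least two nonzero parts. These are injective and receive no map from $L$.

(b) The dual of the $\alpha$-weight space of $A(d)\lot_SL$ is $\RHom_S(L,\Div^\alpha\V)$, where $\Div^\alpha\V=(\Sym^\alpha\V^*)^*$. By (a) this vanishes unless $\alpha$ has only one nonzero part. The Koszul complex of $\Sym\V$ and the dual of that of $\Sym\V^*$ are exact sequences
\[
0\to\Lambda^d\V\to\dots\to\Sym^d\V\to0,\qquad 0\to\Div^d\V\to\dots\to\Lambda^d\V\to0.
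\]
Here $\Lambda^d\V$ is the simple module of highest weight $(1^d)$. Each sequence has $d-1$ middle terms, all of them tensor products as in (a). Since $\RHom_S(L,\Sym^d\V)=k$, we get $\RHom_S(L,\Div^d\V)=k[2-2d]$. So the homology of $A(d)\lot_SL$ lies in degree $2d-2$ and has the character of $L$.
\end{proof}

\subsection{\bf A triangle of bimodules}
The trace form identifies $A(d)=S^*$ with the quotient of $\End_k(\V^{\otimes d})$ by its commutators with $\He_q(d)$. Hence $\Tr$ induces a map of $S$-bimodules $\tau\colon A(d)\to S$. It is equal to its own transpose.

Call a bounded complex $X$ of $S$-bimodules \emph{negligible} if $X\lot_SL=0$. By Lemma~\ref{lem:vanish}(a) and linear duality, a tensor product of two bicomodules of positive degrees is negligible.

\begin{lemma}\label{lem:triangle}
In the Verdier quotient of $\D^b(S\otimes S^{\rm op})$ by the negligible complexes, there is an exact triangle $\cone(\tau)\to\bar S\to\bar S[2u]\to$.
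\end{lemma}

\begin{proof}
Let $\g$ be the span of the $t_{ij}^l$, a self-dual bicomodule, and put $\mathcal K=\g A(d-l)\subseteq A(d)$. We first show that $\ker\tau=\mathcal K$.

By Higman's criterion, the image of $\tau$ consists of the endomorphisms of $\V^{\otimes d}$ that factor through a projective $\He_q(d)$-module. This is the ideal $SfS$. So $\ker\tau=(SfS)^\perp$ is the largest sub-bimodule killed by $f$. It contains $\mathcal K$, since every weight of $\mathcal K$ has an entry at least $l$.

By Frobenius reciprocity and \eqref{eq:mackey}, $\End_{\He_q(d)}(\V^{\otimes d})\cong\bigoplus_a\End_{\He_q(a)}(k)$. Here $a$ runs over the $n\times n$ matrices of nonnegative integers with sum $d$, read as compositions. The same formula holds for stable endomorphisms, and $k$ is projective over $\He_q(a)$ exactly when all $a_{ij}<l$. Thus $\dim SfS$ is the number of matrices with all entries less than $l$. By (Q3) this is $\dim A(d)/\mathcal K$. It follows that $\ker\tau=\mathcal K$ and $\operatorname{coker}\tau\cong\mathcal K^*$.

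By (Q3) the Koszul complex on the $t_{ij}^l$ gives an exact sequence of bimodules
\[
0\to\Lambda^u\g\to\Lambda^{u-1}\g\otimes A(l)\to\dots\to\g\otimes A(d-l)\to\mathcal K\to0.
\]
There is also the classical Koszul complex
\[
0\to\Div^u\g\to\Div^{u-1}\g\otimes\g\to\dots\to\Lambda^u\g\to0,
\]
in which $\Div^u\g\cong\bar S$. The $u-1$ middle terms of these sequences, and of the dual of the first, are negligible. In the quotient category we therefore have
\[
\mathcal K\cong\Lambda^u\g[u-1]\cong\bar S[2u-2],\qquad\mathcal K^*\cong\Lambda^u\g[1-u]\cong\bar S.
\]
Substitute these in the truncation triangle $\cone(\tau)\to\mathcal K^*\to\mathcal K[2]\to$.
\end{proof}

\subsection{\bf Formality}
Consider the dg algebra with zero differential
\[
E_d=k[z_0,\dots,z_r]/(z_0^p,\dots,z_{r-1}^p,z_r^l),\qquad\deg z_i=2p^i.
\]
It is concentrated in the even degrees $0,\dots,2d-2$. We have $E_d=\bar E\otimes k[z_r]/(z_r^l)$, where $\bar E$ is the corresponding algebra for $q=1$ in degree $u$. In degree one we put $E_1=k$ and $L=\LL=\V$.

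For $q=1$ the ring $\Ext^\bullet_S(L,L)$ was computed by Friedlander and Suslin \cite{FS}, and related formality results are due to Cha\l upnik \cite{Ch}. Deturck \cite{De} has made quantum Ext computations for odd $l$. The class constructed in Step 3 below plays the role of a universal class in the sense of Touz\'e \cite{Tou}. The proof does not use these results.

\begin{theorem}\label{thm:formal}
There is a dg $S\otimes E_d$-module $\LL$, isomorphic to $L$ in $\D(S)$, for which $E_d\to\Ext^\bullet_S(L,L)$ is an isomorphism. It can be chosen so that $\LL\cong\bar\LL^{[1]}$ in $\D(S\otimes\bar E)$. Moreover, $\bar S\lot_SL\in\Thick(\bar L)$.
\end{theorem}

\begin{proof}
By induction on the degree, for all $q$ at once, we may assume that $\bar\LL$ has been constructed. We use the following remark twice.

\smallskip\noindent
$(*)$ \emph{Let $B$ be $S$ or $\bar S$, and let $X,X'$ be dg $B\otimes\bar E$-modules. If $\Ext^i_B(X,X')=0$ for all $i\ge i_0$, then $\Ext^i_{B\otimes\bar E}(X,X')=0$ for all $i\ge i_0$.}
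\smallskip

Indeed, the normalized bar resolution gives $\RHom_{B\otimes\bar E}(X,X')$ a complete filtration with quotients $\Hom_k((\bar E^{>0}[1])^{\otimes a},\RHom_B(X,X'))$, and $\bar E^{>0}[1]$ lies in positive degrees.

\smallskip\noindent\emph{Step 1: the complex $\bar S\lot_SL$.}
Put $\bar N=\bar S\lot_SL$ and $N=\bar N^{[1]}$. Lemma~\ref{lem:triangle} gives an exact triangle
\[
N'\longrightarrow N\xrightarrow{\ \delta\ }N[2u]\longrightarrow,\qquad N'=\cone(\tau)\lot_SL.
\]
The map $S\to\cone(\tau)$ induces $v\colon L\to N'\to N$, and $\delta v=0$. Both $\delta$ and $v$ come from maps of bimodule complexes, so they commute with the action of $\Ext^\bullet_S(L,L)$. For the same reason, replacing $L$ by $\bar\LL^{[1]}$ lifts $\delta$ to $\D(S\otimes\bar E)$.

By Lemma~\ref{lem:vanish}(b), $N'$ has homology $L$ in homological degrees $0$ and $2d-1$, and no other homology. So $v$ is an isomorphism on $\Ho_0$, and $\delta\colon\Ho_i(N)\to\Ho_{i-2u}(N)$ is bijective for $0<i<2d-1$ and for $i>2d$. The homology of $N$ is bounded and lies in degrees $i\ge0$. It must therefore be $L$ in degrees $0,2u,\dots,2u(l-1)$ and zero elsewhere. Since $\Ext^i_{\bar S}(\bar L,\bar L)=0$ for $i>2u-2$, it follows that
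\begin{equation}\label{eq:split}
\bar N\cong\bigoplus_{i=0}^{l-1}\bar L[2ui]\quad\text{in }\D(\bar S),
\end{equation}
with no nonzero maps between different summands. Let $\pi_i$ be the projections, with $\pi_0$ the counit of adjunction.

\smallskip\noindent\emph{Step 2: the Ext algebra.}
Adjunction gives an $\bar E$-linear isomorphism $\Ext^\bullet_S(L,L)\cong\Ext^\bullet_{\bar S}(\bar N,\bar L)$. It sends $a$ to $\pi_0a_N$, where $a_N$ is the endomorphism of $\bar N$ induced by $a$. Let $\zeta$ be the class of degree $2u$ with $\pi_0\zeta_N=\pi_1$. Then $\zeta_N$ maps $\Ho_{2u}(N)$ bijectively to $\Ho_0(N)$. As it commutes with $\delta$, it maps $\Ho_{2ui}(N)$ bijectively to $\Ho_{2u(i-1)}(N)$ for $0<i<l$. Thus $\pi_0\zeta_N^i$ is a nonzero multiple of $\pi_i$. So $1,\zeta,\dots,\zeta^{l-1}$ is a basis of $\Ext^\bullet_S(L,L)$ over $\bar E$.

\smallskip\noindent\emph{Step 3: lifting $\zeta$.}
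By \eqref{eq:split} and $(*)$, the group $\Ext^1_{\bar S\otimes\bar E}$ from $\bar\LL$ to the fibre of $\pi_0$ vanishes. So $\pi_0$ has a section $\sigma$ in $\D(\bar S\otimes\bar E)$. Then $\zeta'=\pi_0\delta\sigma$ is an endomorphism of $\bar\LL^{[1]}$ of degree $2u$ in $\D(S\otimes\bar E)$.

Now work in $\D(S)$. Negative Ext groups vanish, so $\pi_0\delta=\zeta'\pi_0+\gamma\pi_1$ for some scalar $\gamma$. We have $\gamma\ne0$ because $\delta$ is bijective on $\Ho_{2u}$. Also $\pi_1v=\pi_0\zeta_Nv=\pi_0v\zeta$, and $\pi_0v$ is a nonzero scalar. The equation $\delta v=0$ now gives $\zeta'=-\gamma\zeta$. Hence $\zeta$ lifts to $\D(S\otimes\bar E)$.

\smallskip\noindent\emph{Step 4: the relation $z_r^l=0$.}
Let $X$ be a semifree resolution of $\bar\LL^{[1]}$ over $S\otimes\bar E$, and let $\mathcal E$ be its dg endomorphism algebra. By Step 2 and $(*)$, $\Ho^i(\mathcal E)=0$ for $i\ge2d-1$.

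Let $\Omega\to k[z_r]/(z_r^l)$ be the minimal resolution by a free dg algebra. It has one generator $g_a$ for each group $\operatorname{Tor}_a(k,k)$ with $a\ge1$, and the differential of $g_a$ involves only earlier generators. The degrees are
\[
\deg g_{2b+1}=2b(d-1)+2u,\qquad\deg g_{2b}=2b(d-1)+1.
\]
Send $g_1$ to a cocycle lifting $\zeta$. For $a\ge2$, the obstruction to defining the image of $g_a$ lies in $\Ho^{\deg g_a+1}(\mathcal E)=0$. We obtain a map $\Omega\to\mathcal E$, which makes $X$ a dg module over $S\otimes\bar E\otimes\Omega$. Transport it along the quasi-isomorphism $\bar E\otimes\Omega\to E_d$ to get $\LL$. By Step 2, the map $E_d\to\Ext^\bullet_S(L,L)$ is bijective.
\end{proof}

\section{Cuspidal Supports}

\subsection{\bf Truncated polynomial algebras}
Let $E=k[z_1,\dots,z_t]/(z_1^{n_1},\dots,z_t^{n_t})$, where $n_i\ge2$, the $z_i$ have positive even degrees, and the differential is zero. The dg modules with finite-dimensional cohomology form $\Thick(k)\subseteq\D(E)$. Let $\T(E)$ be the ind-completion of this category. The following proof adapts the Koszul complex method of \cite{ABIM,BIK3} to the graded case.

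\begin{prop}\label{prop:ci}
A polynomial ring $P=k[\chi_1,\dots,\chi_t]$, with $\deg\chi_i=2-n_i\deg z_i$, acts on $\T(E)$ through Hochschild classes. The $P$-module $\Ext^\bullet_E(k,k)$ is free of finite rank, and $\Gamma_\q\T(E)$ is minimal for every $\q\in\Spec P$.
\end{prop}

\begin{proof}
Let $Q=k[z_1,\dots,z_t]$. Replace $E$ by the quasi-isomorphic Koszul complex $E'=Q\langle\xi_1,\dots,\xi_t\rangle$, where $d\xi_i=z_i^{n_i}$. The diagonal bimodule is resolved by adjoining to $E'\otimes_QE'$ divided power variables $\theta_i$ with $d\theta_i=\xi_i\otimes1-1\otimes\xi_i$. Put $\chi_i=\partial/\partial\theta_i$. These are the usual cohomology operators, and $\Ext^\bullet_E(k,k)$ is free of rank $2^t$ over $P$. By (S3), each $\Gamma_\q\T(E)$ is nonzero.

Let $\Lambda=k\otimes_QE'$, the exterior algebra on the $\xi_i$. The $\chi_i$ are $Q$-linear, so they also act on $\T(\Lambda)$. Base change $g^*=k\lot_Q-$ and restriction $g_*$ preserve finite-dimensional cohomology and are $P$-linear. The BGG correspondence gives $\T(\Lambda)\simeq\D(P)$, where $P$ has zero differential. Every $\Gamma_\q\D(P)$ is minimal \cite[\S5]{BIK3}.

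The object $g_*g^*M$ is, up to shift, the iterated cone of $z_1,\dots,z_t$ on $M$. These are nilpotent central operators, so $\Loc(g_*g^*M)=\Loc(M)$. Now let $M,M'\in\Gamma_\q\T(E)$ with $M\ne0$. Then $g^*M\ne0$, so $g^*M'\in\Loc(g^*M)$. Applying $g_*$ gives $M'\in\Loc(M)$.
\end{proof}

For an $l$-$p$-parabolic composition $\lambda$, put $E_\lambda=\bigotimes_iE_{\lambda_i}$. A part $lp^r$ contributes operators $\chi_0,\dots,\chi_r$. Let $P_\lambda$ be the ring obtained by inverting the last operator of each part:
\[
P_\lambda=\bigotimes_{\lambda_i=lp^{r_i}}k[\chi_0,\dots,\chi_{r_i-1},\chi_{r_i}^{\pm1}].
\]

\subsection{\bf Inverting the Euler class}
Let $\U_J$ be the set of primes in $\Spec\HH^{\rm ev}(\He_J)$ that do not contain $e_J$. We call them \emph{cuspidal}.

\begin{theorem}\label{thm:cusp}
Let $\lambda$ be the composition corresponding to $J$.
\begin{itemize}
\item[(a)] If $\lambda$ is not $l$-$p$-parabolic, then $\U_J=\emptyset$.
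\item[(b)] If $\lambda$ is $l$-$p$-parabolic, there is a homeomorphism $\U_J\cong\Spec P_\lambda$, compatible with reordering the parts.
\item[(c)] For every $\q\in\U_J$, the category $\Gamma_\q\T_J$ is minimal.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\mathsf C=\T_J[e_J^{-1}]$. By Theorem~\ref{thm:chern} and (S2), the $e_J$-torsion objects are generated by the modules induced from proper parabolic subalgebras. So $\mathsf C$ is the quotient of $\T_J$ by the permutation modules $k{\uparrow_K^J}$ with $K\ne J$, and it is generated by $k$.

(a) Suppose that a part $a>1$ is not of the form $lp^r$. By the $q$-Lucas theorem, some Gaussian coefficient $\binom ab_q$ with $0<b<a$ is nonzero. Then $k$ is a summand of $M^{(b,a-b)}$, so $\mathsf C=0$. Now use \eqref{eq:nonzero}.

(b) and (c). Write $S$, $L$, $\LL$ and $f$ for the tensor products, over the parts of $\lambda$, of the objects of Section 4. Let $I^0=\boxtimes_i\Sym^{\lambda_i}\V$ be the injective hull of $L$. Let $\mathcal I$ be the class of finite sums of the other indecomposable injectives. By (Q1), it is the additive closure of the products of symmetric powers indexed by proper refinements of $\lambda$.

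The functor $G=\RHom_S(\LL,-)\colon\D(S)\to\D(E_\lambda)$ kills $\mathcal I$ and sends $I^0$ to $k$. We claim that it induces an equivalence
\begin{equation}\label{eq:equiv}
\D(S)/\Loc(\mathcal I)\simeq\T(E_\lambda).
\end{equation}
This is a Koszul duality statement of the kind studied in \cite{KY}. It suffices to show that $G$ identifies the graded endomorphisms of $I^0$ in $\D^b(S)/\Thick(\mathcal I)$ with $\Ext^\bullet_{E_\lambda}(k,k)$.

Construct a complex $\hat I=(I^0\to I^1\to\cdots)$ as follows. At each stage, factor out of the cokernel its largest submodule having only $L$ as a composition factor, and take the injective hull of the quotient. Then $I^a\in\mathcal I$ for $a>0$, so $G\hat I\cong GI^0$. All cohomology modules of $\hat I$ lie in $\Thick(L)$, so $\hat I\in\Loc(L)$. In particular there are no nonzero maps from $\hat I$ to $\Thick(\mathcal I)$.

For a bounded complex $X$ of injectives, $\Hom(\hat I,X)=\Hom(\hat I^{\le a},X)$ for large $a$, where $\hat I^{\le a}$ is the brutal truncation. Each $\hat I^{\le a}\to I^0$ has its cone in $\Thick(\mathcal I)$. It follows that the maps from $I^0$ to $X$ in the Verdier quotient are given by $\Hom(\hat I,X)$. By Theorem~\ref{thm:formal}, $G$ is bijective on graded maps out of the compact object $L$, and hence on maps out of $\hat I$. So $\Hom^\bullet(\hat I,I^0)\cong\Ext^\bullet_{E_\lambda}(k,k)$, which proves \eqref{eq:equiv}.

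The functor $X\mapsto fX$ identifies $\D^b(\He_J)$ with the quotient of $\D^b(S)$ by the simple modules that it kills. By (Q2) and \eqref{eq:equiv}, $\mathsf C$ is therefore the quotient of $\T(E_\lambda)$ by the images of these simple modules under $G$.

First let $\lambda$ have a single part $lp^r$. By (Q4) and Lemma~\ref{lem:vanish}(a), only Frobenius twists $X^{[1]}$ contribute, and all twists are killed by $f$. Since $\bar S\lot_SL\in\Thick(\bar L)$, composition gives an isomorphism of dg $E_\lambda$-modules
\[
\RHom_{\bar S}(\bar\LL,X)\lot_{\bar E}E_\lambda\ \cong\ \RHom_{\bar S}(\bar S\lot_S\LL,X)\ =\ G(X^{[1]}).
\]
The first factor always lies in $\Thick(k)$, and it is $k$ when $X$ is the injective hull of $\bar L$. So these objects generate the same thick subcategory as $k[z_r]/(z_r^l)$, whose support is $Z(\chi_r)$.

For general $\lambda$, a simple module is killed by $f$ exactly when one of its tensor factors is. By the K\"unneth formula, the objects being factored out have as joint support the union of the hyperplanes $Z(\chi_{r_i})$. By Proposition~\ref{prop:ci} and (S1), they generate all objects supported there. Thus $\mathsf C$ is obtained from $\T(E_\lambda)$ by inverting the $\chi_{r_i}$. In particular $\Gamma_{\q'}\mathsf C$ is minimal for each $\q'\in\Spec P_\lambda$.

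By Lemma~\ref{lem:functors}(a), the identity functor of $\mathsf C$ has endomorphism ring $\HH^\bullet(\He_J)[e_J^{-1}]$. The ring $P_\lambda$ maps to it, giving a continuous map $\U_J\to\Spec P_\lambda$, $\q\mapsto\q'$. By \eqref{eq:nonzero} and (S5), $0\ne\Gamma_\q\T_J\subseteq\Gamma_{\q'}\mathsf C$. Minimality forces equality, which proves (c) and shows that the map is injective. It is surjective by (S1), since each $\Gamma_{\q'}\mathsf C$ is nonzero. By (S2), a closed subset of $\U_J$ is the support of a compact object of $\mathsf C$, so its image is closed by (S3). Finally, the construction is made factor by factor, so it is compatible with reordering.
\end{proof}

\section{Parabolic Ideals and Complexity}

\subsection{\bf Minimal ideals}
A \emph{cuspidal pair} is a pair $(J,\q)$ with $\q\in\U_J$. Two pairs are \emph{conjugate} if a conjugation, in the sense of Section~\ref{s:notation}, carries one to the other. Each pair lies over a prime of $R$, namely the inverse image of $\q$.

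\begin{prop}\label{prop:minimal}
Over each $\PP\in\Spec R$ there lies exactly one conjugacy class of cuspidal pairs. If $0\ne M\in\Gamma_\PP\T_\Pi$, then $\Loc(\Theta M)=\Gamma_\PP\T_\Pi$.
\end{prop}

\begin{proof}
Fix $\p\in\Spec C$, and let $j\ge0$ be the largest index with $c_j\notin\p$. If $|K|<j$, then $c_j$ acts on $\Gamma_\p\T_K$ both invertibly and as zero, so $\Gamma_\p\T_K=0$. If $|K|>j$, then $c_{|K|}\in\p$, so every $M\in\Gamma_\p\T_K$ lies in $\Loc(M\kos e_K)$. By Theorem~\ref{thm:chern}(b) and induction on $|K|$,
\begin{equation}\label{eq:generate}
M\in\Loc\bigl(M{\downarrow_J}{\uparrow^K}:J\subseteq K,\ |J|=j\bigr)\quad\text{for all }M\in\Gamma_\p\T_K.
\end{equation}
The cuspidal pairs over $\p$ are exactly the pairs $(J,\q)$ with $|J|=j$ and $\q$ over $\p$. By Proposition~\ref{prop:fg} there are finitely many, and $\Gamma_\p\T_J=\prod_\q\Gamma_\q\T_J$ by (S5).

For a conjugacy class $x$ of such pairs, let $\T_K^x$ be the localizing subcategory of $\T_K$ generated by the objects induced from $\Gamma_\q\T_J$, for $(J,\q)\in x$ with $J\subseteq K$. Apply \eqref{eq:mackey} to such an induced object. Every term that involves restriction to a proper subset of $J$ vanishes. Hence restriction maps $\T_K^x$ into $\T_{K'}^x$ for $K'\subseteq K$. When $|K|=j$, the categories $\T_K^x$ for different $x$ are orthogonal. By adjunction the same holds for all $K$. Together with \eqref{eq:generate} this gives decompositions
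\begin{equation}\label{eq:product}
\Gamma_\p\T_K=\prod_x\T_K^x,
\end{equation}
compatible with restriction. Each $\T_\Pi^x$ is nonzero, because an object is a summand of the restriction of its induction.

Let $0\ne M\in\T_\Pi^x$. By \eqref{eq:generate}, some $M{\downarrow_J}$ has a nonzero summand in $\Gamma_\q\T_J$ with $(J,\q)\in x$. By Theorem~\ref{thm:cusp}(c), $\Loc(\Theta_JM)$ contains every object induced from $\Gamma_\q\T_J$. Conjugate pairs give the same induced objects, so $\Loc(\Theta M)=\T_\Pi^x$. This also shows that $\T_\Pi^x\subseteq\Gamma_\PP\T_\Pi$, where $\PP$ is the prime of $R$ under $(J,\q)$. Thus \eqref{eq:product} refines the decomposition $\Gamma_\p\T_\Pi=\prod_\PP\Gamma_\PP\T_\Pi$, whose factors are nonzero by \eqref{eq:nonzero}. It remains to show that there are at least as many primes $\PP$ over $\p$ as classes $x$.

Let a hat denote localization at $\p$ followed by graded completion. By Lemma~\ref{lem:functors}, projection onto the factor $x$ of \eqref{eq:product} defines an idempotent $\varepsilon_K^x\in\widehat{\HH}{}^\bullet(\He_K)$ of degree zero. The idempotents $\varepsilon_\Pi^x$ and $\varepsilon_K^x$ have the same image in $\widehat{\HH}{}^\bullet(\He_K,\He)$. Indeed, both give the projection of the functor $M\mapsto\Gamma_\p M{\downarrow_K}$ onto its component in $\T_K^x$. Now $R$ is the kernel of the difference map
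\[
\bigoplus_{K\subseteq\Pi}\HH^{\rm ev}(\He_K)\longrightarrow\bigoplus_{K\subseteq\Pi}\HH^{\rm ev}(\He_K,\He),\qquad(a_K)\mapsto(a_\Pi-a_K),
\]
and completion is exact on finitely generated $C$-modules. So the $\varepsilon_\Pi^x$ are nonzero orthogonal idempotents of $\widehat R$. This ring is a product of graded local rings, one for each $\PP$ over $\p$, and the required inequality follows.
\end{proof}

\subsection{\bf The classification}
Recall that $k$ is any field and that $\He$ is the Hecke algebra of any Young subgroup.

\begin{theorem}\label{thm:main}
\begin{itemize}
\item[(a)] For $M,N\in\T(\He)$, one has $\supp N\subseteq\supp M$ if and only if $N\in\Loc(\Theta M)$. For $M,N\in\D^b(\He)$, one has $V(N)\subseteq V(M)$ if and only if $N\in\Thick(\Theta M)$.
\item[(b)] Every closed subset of $\Spec R$ equals $V(M)$ for some $M\in\D^b(\He)$.
\item[(c)] Support gives a bijection between the localizing parabolic ideals of $\T(\He)$ and the subsets of $\Spec R$. It gives a bijection between the thick parabolic ideals of $\D^b(\He)$ and the specialization closed subsets of $\Spec R$.
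\item[(d)] The same holds for $\operatorname{StMod}\He$ and $\operatorname{stmod}\He$, with $\Proj R$ in place of $\Spec R$.
\item[(e)] For $\He=\He_q(d)$, restriction induces a bijection
\[
\coprod_\lambda(\Spec P_\lambda)/\operatorname{Aut}(\lambda)\longrightarrow\Spec R.
\]
Here $\lambda$ runs over the $l$-$p$-parabolic partitions of $d$, and $\operatorname{Aut}(\lambda)$ permutes equal parts.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The functor $\Theta$ is $R$-linear, so it commutes with $\Gamma_\PP$. By (S1) and Proposition~\ref{prop:minimal}, $\Loc(\Theta M)$ is generated by the categories $\Gamma_\PP\T(\He)$ with $\PP\in\supp M$. By (S1) again, it consists of all objects supported in $\supp M$. The second statement follows from (S6).

(b) Since $\Theta k$ generates, \eqref{eq:nonzero} gives $V(k)=\Spec R$. By (S2), the iterated cone of $a_1,\dots,a_t$ on $k$ has support $Z(a_1,\dots,a_t)$.

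(c) The objects supported in a given set form a parabolic ideal. By \eqref{eq:nonzero} and (b), the set can be recovered from this ideal in both cases. Conversely, a localizing parabolic ideal contains $\Gamma_\PP\T(\He)$ whenever $\PP$ is in the support of one of its objects, so it is determined by its support. Finally, suppose that $V(N)$ lies in the support of a thick parabolic ideal. As $V(N)$ has finitely many generic points, $V(N)\subseteq V(M)$ for a single object $M$ of the ideal. By (a), $N$ belongs to the ideal.

(d) The stable categories are the quotients by $\Loc(\He)$ and $\Thick(\He)$. Their parabolic ideals correspond to those containing $\He$, and $V(\He)=\{R^{>0}\}$.

(e) Combine Proposition~\ref{prop:minimal} with Theorem~\ref{thm:cusp}(a),(b).
\end{proof}

\subsection{\bf Rates of growth}
The rate of growth $r(X^\bullet)$ of a graded vector space is the least $c\ge0$ with $\dim X^i=O(i^{c-1})$. The complexity $c(M)$ is the rate of growth of a minimal projective resolution of $M$. The dimension of a closed subset of $\Spec R$ is that of the corresponding affine cone. Part (a) below replaces the tensor product theorem for groups.

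\begin{cor}\label{cor:complexity}
Let $M$ and $N$ be finite-dimensional $\He_q(d)$-modules.
\begin{itemize}
\item[(a)] $V(M)\cap V(N)=\bigcup_{\lambda\vDash d}\Supp_R\Ext^\bullet_{\He_q(\lambda)}(M,N)$.
\item[(b)] $\dim(V(M)\cap V(N))=\max_{\lambda\vDash d}r(\Ext^\bullet_{\He_q(\lambda)}(M,N))$.
\item[(c)] $c(M)=\dim V(M)\le c(k)=\lfloor d/l\rfloor$.
\end{itemize}
\end{cor}

\begin{proof}
(a) The right side is the support of $\Ext^\bullet_\He(\Theta M,N)$, which lies in $V(M)\cap V(N)$. Conversely, let $\PP\in V(M)\cap V(N)$. The object $\Gamma_\PP N$ lies in $\Loc(\Theta M)$ and has a nonzero map to $N_\PP$. Hence $\Ext^\bullet_\He(\Theta M,N)_\PP=\Hom^\bullet(\Theta M,N_\PP)\ne0$.

(b) The rate of growth of a finitely generated graded $R$-module is the dimension of its support.

(c) Take $N=\He/\operatorname{rad}\He$ in (b), so that $V(N)=\Spec R$. The term $\lambda=(d)$ is $c(M)$, and no other term is larger, since restriction preserves projectives. So $c(M)=\dim V(M)\le\dim R=c(k)$. The maps $R\to\HH^{\rm ev}(\He_J)$ are finite. By Theorems~\ref{thm:cusp}(b) and \ref{thm:main}(e), $\dim R$ is therefore the largest number of variables in any $P_\lambda$. This number is $\sum_i(r_i+1)\le\sum_ip^{r_i}\le\lfloor d/l\rfloor$, with equality when $\lambda$ has $\lfloor d/l\rfloor$ parts equal to $l$.
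\end{proof}

\subsection{\bf Characteristic zero}
Let $k=\C$, $\He=\He_q(d)$ and $b=\lfloor d/l\rfloor$. The cohomology ring of $\He_q(l)$ is $\C[x]\otimes\Lambda(y)$ if $l>2$, and it is $\C[y]$ with $x=y^2$ if $l=2$. In both cases $\deg x=2l-2$ and $\deg y=2l-3$. By \cite{BEM}, restriction identifies $\Ext^\bullet_\He(\C,\C)$ with the $\Sigma_b$-invariants in the $b$th graded tensor power of this ring. The variety of $M$ in \cite{NX} is the support of $\bigoplus_J\Ext^\bullet_{\He_J}(\C,M)$ over the subring $\widetilde R=\C[x_1,\dots,x_b]^{\Sigma_b}$.

\begin{cor}
There is a homeomorphism $\Spec\widetilde R\to\Spec R$ carrying the variety of \cite{NX} to $V(M)$ for every $M$. Hence those varieties classify the thick parabolic ideals of $\operatorname{stmod}\He_q(d)$ by the specialization closed subsets of the weighted projective space $\mathbb P(1,2,\dots,b)$.
\end{cor}

\begin{proof}
Let $J$ have type $(l^a,1^{d-al})$. An even Hochschild class gives an even central element of $\Ext^\bullet_{\He_J}(\C,\C)$. Such an element is a polynomial in the $x_i$, modulo the nilpotent ideal generated by the $y_i$ if $l>2$. This gives $\Sigma_a$-equivariant homomorphisms $\psi_a\colon\HH^{\rm ev}(\He_J)\to\C[x_1,\dots,x_a]$ and a homomorphism $\psi\colon R\to\widetilde R$. The latter is finite by Proposition~\ref{prop:fg}.

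An element of $R$ and its image under $\psi$ differ in $\Ext^\bullet_\He(\C,\C)$ by a nilpotent element that commutes with both. So $\psi^*$ maps the variety of \cite{NX} onto $V(M)$. Taking $M=\C$ shows that $\psi^*$ is surjective. It is also closed, so only injectivity remains.

By Theorem~\ref{thm:cusp}, $e_J$ is not nilpotent on $\C$. For $a=1$ it therefore maps to a nonzero multiple of $x$, and it follows that every $\psi_a$ is surjective. The polynomial $\psi_a(e_J)$ is nonzero, has degree $a(2l-2)$, and vanishes when any $x_i$ does. So it is a nonzero multiple of $x_1\cdots x_a$. Hence $\psi_a^*$ embeds $\Spec\C[x_1^{\pm1},\dots,x_a^{\pm1}]$ equivariantly in $\U_J$. Every point of $\Spec\widetilde R$ comes from one of these spectra. By Proposition~\ref{prop:minimal}, two such primes with the same image in $\Spec R$ have the same $a$ and are $\Sigma_a$-conjugate. They then give the same point of $\Spec\widetilde R$.
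\end{proof}

\section{Hecke Algebras of Other Weyl Groups}

\subsection{} Parabolic ideals make sense for every finite Coxeter group. However, Theorem~\ref{thm:main} does not extend to all Weyl groups, whatever ring is used to define supports.

\begin{prop}
Let $W$ have type $B_3$, and let $p=2$ and $q=1$. There are modules $M_1,M_2$ that generate different thick parabolic ideals of $\operatorname{stmod}kW$ but have the same support for every central action of a graded commutative ring.
\end{prop}

\begin{proof}
We have $W\cong\Sigma_4\times\{\pm1\}$. Let $D_1,D_2$ be the two simple $k\Sigma_4$-modules and $M_1,M_2$ their projective covers, all inflated to $W$. A proper parabolic subgroup does not contain $-1$, so $M_i$ restricts to a projective module on it. Hence $\Thick(M_i)$ is a parabolic ideal.

For an inflated module $X$ one has
\[
\widehat{\Ext}{}^\bullet_W(M_i,X)\cong\Hom_{\Sigma_4}(M_i,X)\otimes k[y^{\pm1}],\qquad\deg y=1.
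\]
For $X=D_2$ this vanishes when $i=1$ but not when $i=2$. So $M_2\notin\Thick(M_1)$.

On the other hand, $\End_{\Sigma_4}(M_i)$ is local, so a homogeneous central operator is either invertible or nilpotent on $M_i$. Since $\widehat{\Ext}{}^\bullet_W(M_1,M_2)\ne0$, the same alternative holds for both modules. Their annihilators therefore have the same radical.
\end{proof}

\subsection{} In type $A$, the step that rules out such examples is the minimality of cuspidal primes, Theorem~\ref{thm:cusp}(c). We do not know whether this holds over $\C$ for the equal parameter Hecke algebras of the other Weyl groups.

\end{document}
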